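\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\rr}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\sn}{S^{n-1}}
\newcommand{\kno}{\mathcal K^n_o}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\title[Minkowski problems for curvature measures]{Uniqueness and non-uniqueness in the Minkowski problems for curvature measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

A Minkowski problem has two parts: to decide which data come from a convex body, and to decide whether the data determine the body. The second part is usually settled by an inequality of Brunn--Minkowski type. This is how Aleksandrov and Fenchel \& Jessen proved that each of the area measures $S_1(K,\cdot),\dots,S_{n-1}(K,\cdot)$ determines a convex body $K\subset\rn$ up to translation, see \cite[\S8.1]{S14}. The same principle is behind recent uniqueness theorems for logarithmic Minkowski problems, see \cite{LLS}.

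Huang, Lutwak, Yang and Zhang \cite{HLYZ} found the duals of Federer's curvature measures and showed that the Minkowski problem for them is variational. Much is now known about that problem. For even measures and indices $q\in(0,n)$, the existence question was settled in \cite{HLYZ,BLYZZ}. For uniqueness and non-uniqueness, see \cite{Zh,XY}.

Less is known about Federer's curvature measures \cite{F59} themselves. They live on the boundary of the body, and there are two natural ways to carry the data to the unit sphere: along the rays from the origin, or by the outer unit normal. The first gives the general Aleksandrov problem, which is listed in \cite{HLYZ} among the major open problems of the subject. The second, applied to the density of the measure, gives a problem of Aleksandrov and Chern. For intermediate indices, no Brunn--Minkowski inequality is available for either problem.

We show that the two problems behave in opposite ways. In the first, uniqueness holds for all convex bodies and all indices. In the second, uniqueness fails from dimension four on. In particular, Aleksandrov's theorem that a closed convex surface in $\rr^3$ is determined by its mean curvature as a function of the normal is false in every higher dimension.

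\subsection{Curvature measures prescribed along rays}
Let $K$ be a convex body with the origin in its interior. Write $C_j(K,\cdot)$ for the image on $\sn$, under radial projection, of the $j$-th curvature measure of $K$.
\smallskip

\noindent
{\bf The general Aleksandrov problem.}
{\it Let $1\le j\le n-1$. Which measures on $\sn$ are of the form $C_j(K,\cdot)$, and do they determine $K$?}
\smallskip

The corresponding problem for $j=0$ was solved by Aleksandrov \cite{Al42}. For $1\le j\le n-2$ and smooth positive densities, Guan, Lin and Ma \cite{GLM} found a sufficient condition for a convex solution, and Guan, Li and Li \cite{GLL} proved that an admissible star-shaped solution always exists. Smooth solutions are unique by the maximum principle. We remove all smoothness assumptions.
\smallskip

\noindent
{\bf Uniqueness for the general Aleksandrov problem.}
{\it Let $1\le j\le n-1$. If $C_j(K,\cdot)\le C_j(L,\cdot)$, then $K\subset L$. In particular, $C_j(K,\cdot)$ determines $K$. Moreover, $K$ depends continuously on $C_j(K,\cdot)$.}
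\smallskip

Together with the theorem of Guan, Lin and Ma, our argument shows that the $n$-th dual area measure of every convex body in this class is a curvature measure of each order $1\le j\le n-2$.

\subsection{Curvature prescribed as a function of the normal}
Suppose now that $\partial K$ is smooth and has positive curvature. Let $\kappa_K(u)$ be the $(n-1)$-tuple of principal curvatures at the boundary point with outer unit normal $u$, and let $\sigma_k$ be the $k$-th elementary symmetric function. Up to a constant factor, $\sigma_k(\kappa_K)$ is the density of the $(n-1-k)$-th curvature measure with respect to surface area.
\smallskip

\noindent
{\bf The Aleksandrov--Chern problem.}
{\it Let $1\le k\le n-1$. Which functions on $\sn$ are of the form $u\mapsto\sigma_k(\kappa_K(u))$, and do they determine $K$ up to translation?}
\smallskip

The problem goes back to Aleksandrov \cite{Al56} and Chern \cite{Ch}. For $k=n-1$ it is the classical Minkowski problem. Guan and Guan \cite{GG} proved existence for smooth positive data that are invariant under a group of isometries without fixed points, and so for all smooth positive even data. Data without symmetry were treated by Sheng, Trudinger and Wang \cite{STW}.

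Uniqueness is known for $k=n-1$ and for constant data. It is also known for $n=3$, where Aleksandrov's uniqueness theorem covers every smooth symmetric function of the principal curvatures with positive partial derivatives, see \cite{Al56,GWZ}. To our knowledge, the uniqueness question has remained open for all $n\ge4$ and $1\le k\le n-2$, including the case of mean curvature.

Aleksandrov's theorem rests on a linear fact: a function on $\rr^3$ that is homogeneous of degree one and solves a uniformly elliptic equation $\sum a_{il}\partial_i\partial_l\varphi=0$ is linear. This fact is known to fail in $\rr^4$, see \cite{HNY}. That does not decide the question, because in a geometric problem the coefficients are dictated by the body. Indeed, $\sigma_k$ of the principal \emph{radii} determines the body in every dimension.

Our main result is the following.
\smallskip

\noindent
{\bf Non-uniqueness for the Aleksandrov--Chern problem.}
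{\it Let $n\ge4$ and $1\le k\le n-3$. There exist origin-symmetric convex bodies $K,L\subset\rn$, with real analytic boundaries of positive curvature, that are not congruent and satisfy
\[
\sigma_k(\kappa_K(u))=\sigma_k(\kappa_L(u))\qquad\text{for all } u\in\sn .
\]}

The body $K$ is an outer parallel body of an ellipsoid. The proof applies to a wide class of curvature functions that are positive on the cylinder $S^{n-3}\times\rr^2$, see Theorem \ref{main}. As one consequence, the ratio $dS_i(K,\cdot)/dS_j(K,\cdot)$ of two area measures does not determine $K$ when $2\le i<j\le n-1$, although each of the two measures does.

The idea is as follows. For bodies with two rotational symmetries the linearized equation is self-adjoint, and at the ball it has exactly one negative eigenvalue. We show that it has at least two at a body close to the unit neighborhood of a large two-dimensional disc. One comes from the nearly flat side of this body and the other from its rim. Hence an eigenvalue changes sign on the way from the ball to this body, and a second solution branches off.

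Two limitations should be stated. We do not characterize the admissible data in either problem. Also, for $n\ge4$ we do not decide uniqueness in the Aleksandrov--Chern problem for the one remaining index $k=n-2$.

\section{Preliminaries}

\subsection{Convex bodies and their curvature measures}
General facts about convex bodies are taken from Schneider \cite{S14}. Let $B$ be the unit ball of $\rn$ and $\omega_n$ its volume. Let $\kno$ be the class of convex bodies with the origin in the interior. The support function and the radial function of $K\in\kno$ are denoted by $h_K$ and $\rho_K$. The total mass of a measure $\mu$ is $|\mu|$.

Let $1\le j\le n-1$. We need the following properties of the measures $C_j(K,\cdot)$, see \cite[\S4.2]{S14}.
\begin{itemize}
\item[(C1)] $C_j(\lambda K,\cdot)=\lambda^jC_j(K,\cdot)$ for $\lambda>0$.
\item[(C2)] If $\rho_K=\rho_L$ on an open subset of $\sn$, then the restrictions of $C_j(K,\cdot)$ and $C_j(L,\cdot)$ to that set coincide.
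\item[(C3)] The map $K\mapsto C_j(K,\cdot)$ is weakly continuous on $\kno$.
\item[(C4)] $|C_j(K,\cdot)|=nW_{n-j}(K)$, where $W_{n-j}$ is the quermassintegral.
\end{itemize}
The number $W_{n-j}(K)$ is proportional to the mean volume of the $j$-dimensional projections of $K$, and $W_{n-j}(B)=\omega_n$. In particular, $W_{n-j}$ is strictly increasing on $\kno$ with respect to inclusion.

\subsection{Curvature functions}
Except in Section \ref{radial}, we assume that $n\ge4$. Let $\Gamma$ be the set of points of $[0,\infty)^{n-1}$ with at most two zero coordinates.

\begin{defi}\label{curvfn}
A \emph{curvature function} is a symmetric function $\Phi:\Gamma\to(0,\infty)$ that is homogeneous of positive degree, extends to a $C^\infty$ function on a neighborhood of $\Gamma$, and has positive partial derivatives on $(0,\infty)^{n-1}$.
\end{defi}

The quotient $\sigma_k/\sigma_l$ is a curvature function when $0\le l<k\le n-3$. Indeed, $\sigma_k$ and $\sigma_l$ are positive on $\Gamma$. If $s_i$ denotes $\sigma_i$ of the variables other than the $p$-th, and $s_{-1}=0$, then
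\[
\partial_p(\sigma_k/\sigma_l)=(s_{k-1}s_l-s_ks_{l-1})/\sigma_l^2 .
\]
This is positive on $(0,\infty)^{n-1}$ by Newton's inequalities. Another example is the sum of the squares of the variables.

Fix a curvature function $\Phi$. After replacing it by a power, we may assume that its degree is $1$.

Fix $\alpha\in(0,1)$. Suppose $h\in C^{2,\alpha}(\sn)$ and the matrix $\nabla^2h+hI$ is positive definite, where $\nabla^2$ is the Hessian on the sphere. Then $h$ is the support function of a convex body $K$, and the eigenvalues of this matrix are the principal radii of $K$, see \cite[\S2.5]{S14}. For such $h$ put
\[
F(h)=-\log\Phi(\kappa_K).
\]
A smooth symmetric function of the eigenvalues of a symmetric matrix is a smooth function of the matrix, by Glaeser's theorem \cite{Gl}. So $F$ is a smooth map from an open subset of $C^{2,\alpha}(\sn)$ to $C^{\alpha}(\sn)$.

\subsection{Functions with two rotational symmetries}
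Write $\rn=\rr^{n-2}\times\rr^2$ and put
\[
a=n-3\ge1 .
\]
A function or a body is called \emph{invariant} if it is invariant under $O(n-2)\times O(2)$. Invariant functions are even. Write
\[
u=(u'\cos\theta,\,u''\sin\theta),\qquad u'\in S^{a},\quad u''\in S^1,\quad 0\le\theta\le\pi/2 .
\]
An invariant function $\varphi$ on $\sn$ depends only on $\theta$, and primes will denote its derivatives in $\theta$. On invariant functions, spherical Lebesgue measure is a constant multiple of $\cos^a\theta\sin\theta\,d\theta$, and
\begin{equation}\label{lap}
\Delta\varphi=\varphi''+(\cot\theta-a\tan\theta)\varphi' .
\end{equation}
For $0<\theta<\pi/2$, the matrix $\nabla^2\varphi+\varphi I$ is diagonal in every orthonormal frame adapted to the variables $\theta,u',u''$. Its entries are
\[
R_0\varphi=\varphi''+\varphi,\qquad R_1\varphi=\varphi-\varphi'\tan\theta,\qquad R_2\varphi=\varphi+\varphi'\cot\theta,
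\]
with multiplicities $1$, $a$ and $1$.

The variable $t=\sin^2\theta$ is a smooth function on $\sn$. If $\varphi=H(t)$, then
\begin{equation}\label{tform}
\begin{split}
R_0\varphi&=H+2(1-2t)H_t+4t(1-t)H_{tt},\\
R_1\varphi&=H-2tH_t,\\
R_2\varphi&=H+2(1-t)H_t .
\end{split}
\end{equation}

Let $\cH$ be the convex set of positive functions $h=H(t)$, with $H\in C^\infty[0,1]$, whose radii $r_l=R_lh$ are positive for $l=0,1,2$. For $h\in\cH$ put $\kappa_l=1/r_l$ and
\[
\kappa=(\kappa_0,\underbrace{\kappa_1,\dots,\kappa_1}_{a},\kappa_2),\qquad
c_l=\kappa_l^2\,\frac{\Phi_l(\kappa)}{\Phi(\kappa)} .
\]
Here $\Phi_l$ is the partial derivative of $\Phi$ in one of the places occupied by $\kappa_l$. The $c_l$ are smooth positive functions of $t\in[0,1]$. Euler's identity gives
\begin{equation}\label{euler}
r_0c_0+a\,r_1c_1+r_2c_2=1 .
\end{equation}
By \eqref{tform}, $r_0=r_2$ at $t=0$ and $r_0=r_1$ at $t=1$. Since $\Phi$ is symmetric,
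\begin{equation}\label{poles}
c_0=c_2\ \text{ at } t=0,\qquad c_0=c_1\ \text{ at } t=1 .
\end{equation}

\section{Uniqueness for the general Aleksandrov problem}\label{radial}

In this section, $n\ge2$ and $1\le j\le n-1$. As in Aleksandrov's treatment of the integral curvature \cite{Al42}, we compare two bodies on the set where one sticks out of a dilate of the other.

\begin{lemm}\label{stick}
Suppose $K,L\in\kno$. For all but countably many $\lambda$ with $0<\lambda<\max(\rho_K/\rho_L)$, the set $\Omega_\lambda=\{\rho_K>\lambda\rho_L\}\subset\sn$ satisfies
\[
C_j(K,\Omega_\lambda)>\lambda^jC_j(L,\Omega_\lambda).
\]
\end{lemm}

\begin{proof}
The sets $\{\rho_K=\lambda\rho_L\}$ are pairwise disjoint, so all but countably many of them are null sets for $C_j(K,\cdot)$. Take $\lambda$ for which this set is null. Let $M=K\cap\lambda L$ and $\Omega'=\{\rho_K<\lambda\rho_L\}$. Then $\rho_M=\lambda\rho_L$ on the open set $\Omega_\lambda$, and $\rho_M=\rho_K$ on the open set $\Omega'$. Since $\Omega_\lambda$ is not empty, $M$ is a proper subset of $K$. By (C1), (C2) and (C4),
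\begin{align*}
\lambda^jC_j(L,\Omega_\lambda)+C_j(K,\Omega')&\le nW_{n-j}(M)\\
&<nW_{n-j}(K)=C_j(K,\Omega_\lambda)+C_j(K,\Omega').\qedhere
\end{align*}
\end{proof}

\begin{theo}\label{compare}
Suppose $K,L\in\kno$ and $c>0$. If $C_j(K,\cdot)\le c\,C_j(L,\cdot)$, then $K\subset c^{1/j}L$. In particular, $C_j(K,\cdot)=C_j(L,\cdot)$ implies $K=L$.
\end{theo}

\begin{proof}
If the inclusion fails, then Lemma \ref{stick} applies with some $\lambda>c^{1/j}$. It gives $C_j(K,\Omega_\lambda)>c\,C_j(L,\Omega_\lambda)$, contrary to the hypothesis.
\end{proof}

\begin{theo}\label{closed}
No measure $C_j(K,\cdot)$ with $K\in\kno$ is concentrated on a closed hemisphere. If $K_i\in\kno$, and $C_j(K_i,\cdot)$ converges weakly to a finite measure $\mu$ that is not concentrated on a closed hemisphere, then $K_i$ converges to a body $K\in\kno$ with $C_j(K,\cdot)=\mu$.
\end{theo}

\begin{proof}
Given $K\in\kno$ and $v\in\sn$, let $L=\{x\in K: x\cdot v\le\rho_K(v)/2\}$. For $1<\lambda<2$, the set $\Omega_\lambda$ contains $v$ and lies in $\{u:u\cdot v>0\}$. By Lemma \ref{stick}, this open hemisphere has positive measure.

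For the second statement, put $\mu_i=C_j(K_i,\cdot)$. Let $m_i$ be the maximum of $1/\rho_{K_i}$, attained at $v_i\in\sn$. Then $v_i/m_i$ is a boundary point of $K_i$ nearest to the origin. So $h_{K_i}(v_i)=1/m_i$, and $1/\rho_{K_i}(u)\ge m_i(u\cdot v_i)_+$ for all $u\in\sn$. The functions $v\mapsto\int(u\cdot v)_+\,d\mu_i(u)$ converge uniformly on $\sn$ to a positive continuous function. Hence there is a $c>0$ such that, for large $i$,
\begin{equation}\label{lower}
\int_{\sn}\frac{d\mu_i}{\rho_{K_i}}\ge c\,m_i .
\end{equation}
Comparing $K_i$ with $K_i\cap rB$, we see from (C2) and (C4) that
\[
\mu_i(\{\rho_{K_i}<r\})\le n\omega_nr^j .
\]
The set on the left is empty for $r\le1/m_i$. Splitting the integral below at $r=1$, and using $j\ge1$, we get
\begin{equation}\label{upper}
\int_{\sn}\frac{d\mu_i}{\rho_{K_i}}=\int_0^\infty\mu_i(\{\rho_{K_i}<r\})\,\frac{dr}{r^2}
\le n\omega_n(\log m_i)_++|\mu_i| .
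\end{equation}
By \eqref{lower} and \eqref{upper}, the $m_i$ are bounded. So all $K_i$ contain a fixed ball about the origin. The functional $W_{n-j}$ of the convex hull of this ball and a point $x$ tends to infinity with $|x|$. Since the numbers $nW_{n-j}(K_i)=|\mu_i|$ are bounded, the $K_i$ are uniformly bounded.

By Blaschke's selection theorem and (C3), every subsequence has a further subsequence converging to some $K\in\kno$ with $C_j(K,\cdot)=\mu$. By Theorem \ref{compare} there is only one such $K$.
\end{proof}

The $n$-th dual area measure of $M\in\kno$, introduced in \cite{HLYZ}, is the measure $\widetilde S_n(M,\cdot)$ on $\sn$ with density $\rho_M^n/n$.

\begin{coro}
Suppose $1\le j\le n-2$ and $M\in\kno$. There is exactly one $K\in\kno$ with $C_j(K,\cdot)=\widetilde S_n(M,\cdot)$.
\end{coro}

\begin{proof}
Let $k=n-1-j$. Guan, Lin and Ma \cite{GLM} proved that a smooth positive function $f$ on $\sn$ is the density of $C_j(K,\cdot)$ for some $K\in\kno$, provided that $|x|^{n/k}f(x/|x|)^{-1/k}$ has positive definite Hessian on $\rn\setminus\{0\}$. For $f=\rho_M^n/n$, this function is a constant multiple of the gauge of $M$ raised to the power $n/k>1$. So the condition holds when $\partial M$ is smooth with positive curvature. Such bodies are dense in $\kno$, and Theorems \ref{closed} and \ref{compare} complete the proof.
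\end{proof}

\section{An eigenvalue problem associated with\\ the Aleksandrov--Chern problem}

In this section, we reduce non-uniqueness to the sign of one eigenvalue.

\subsection{The linearized equation}
For $h\in\cH$ define
\begin{align}
V(\theta)&=-\int_\theta^{\pi/2}\Big[\Big(\frac{c_2}{c_0}-1\Big)\cot\vartheta-a\Big(\frac{c_1}{c_0}-1\Big)\tan\vartheta\Big]\,d\vartheta,\label{V}\\
q&=\frac{c_0+ac_1+c_2}{c_0},\qquad\qquad w=e^V\cos^a\theta\,\sin\theta .\label{qw}
\end{align}

\begin{lemm}\label{lin}
Suppose $h\in\cH$. Then $V$ and $q$ are smooth on $\sn$. If $\cL_h=\Delta+\nabla V\cdot\nabla+q$, then for each invariant $\varphi\in C^{2,\alpha}(\sn)$,
\begin{equation}\label{DF}
DF(h)\varphi=c_0R_0\varphi+ac_1R_1\varphi+c_2R_2\varphi=c_0\,\cL_h\varphi,
\end{equation}
and
\begin{equation}\label{SL}
\cL_h\varphi=\frac{(w\varphi')'}{w}+q\varphi\qquad\text{for } 0<\theta<\pi/2 .
\end{equation}
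\end{lemm}

\begin{proof}
The function $q$ is smooth in $t\in[0,1]$. By \eqref{poles}, so is
\begin{equation}\label{Vt}
\frac{dV}{dt}=\frac{c_2/c_0-1}{2t}-a\,\frac{c_1/c_0-1}{2(1-t)} .
\end{equation}
The matrices $\nabla^2h+hI$ and $\nabla^2\varphi+\varphi I$ are diagonal in the same frame, so the first equality in \eqref{DF} is the chain rule. The other identities follow from \eqref{lap} and
\[
\frac{w'}{w}=V'+\cot\theta-a\tan\theta=\frac{c_2}{c_0}\cot\theta-a\,\frac{c_1}{c_0}\tan\theta .\qedhere
\]
\end{proof}

Thus $-\cL_h$ is a smooth elliptic operator on $\sn$ that is self-adjoint with respect to $e^Vdu$. On invariant functions, the inner product and the quadratic form are
\[
\langle\varphi,\psi\rangle_h=\int_0^{\pi/2}\varphi\psi\,w\,d\theta,\qquad
Q_h(\varphi)=\int_0^{\pi/2}(\varphi'^2-q\varphi^2)\,w\,d\theta .
\]
Let $\lambda_1(h)\le\lambda_2(h)\le\cdots$ be the eigenvalues of $-\cL_h$ on invariant functions.

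\begin{lemm}\label{spec}
For each $h\in\cH$, the eigenvalues $\lambda_i(h)$ are simple and $\lambda_1(h)<0$. For the support function of the unit ball, $\lambda_2(1)>0$.
\end{lemm}

\begin{proof}
Let $\varphi$ and $\psi$ be invariant eigenfunctions with the same eigenvalue. By \eqref{SL}, the function $w(\varphi\psi'-\psi\varphi')$ is constant. It tends to $0$ as $\theta\to0$, so $\varphi$ and $\psi$ are proportional. Since $q>0$, we have $Q_h(1)<0$, and hence $\lambda_1(h)<0$.

For $h=1$, the operator is $\Delta+n-1$. Invariant functions are even, and the least positive eigenvalue of $-\Delta$ on even functions is $2n$. Hence $\lambda_2(1)\ge n+1$.
\end{proof}

\subsection{From a negative second eigenvalue to two solutions}
The next lemma is an instance of Krasnosel'skii's principle \cite{Kr} that bifurcation occurs when a simple eigenvalue changes sign. We give a direct proof.

\begin{lemm}\label{bif}
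Suppose $h\in\cH$ and $\lambda_2(h)<0$. Let $h_s=1-s+sh$ for $0\le s\le1$. There is an $s_0>0$ with the following property. For each $\eta>0$, there exist $s\in[s_0,1]$ and an invariant $v\in C^{2,\alpha}(\sn)$ such that
\[
0<\|v\|_{C^{2,\alpha}}<\eta\qquad\text{and}\qquad F(h_s+v)=F(h_s).
\]
\end{lemm}

\begin{proof}
Write $\lambda_i(s)$, $\cL_s$, $c_{0,s}$ and $\langle\cdot,\cdot\rangle_s$ for the objects attached to $h_s\in\cH$. The functions $V$ and $q$ depend continuously on $s$ in $C^\infty(\sn)$. By the min-max principle, the $\lambda_i(s)$ are continuous. By Lemma \ref{spec}, we can choose $b>0$ smaller than each of
\[
\lambda_2(0),\qquad-\lambda_2(1),\qquad\min_{0\le s\le1}\big(\lambda_3(s)-\lambda_2(s)\big),
\]
where the arguments now denote values of $s$. Let $s_1$ be the first parameter at which $\lambda_2=-b$, and let $s_0\in(0,s_1)$ be the last parameter before $s_1$ at which $\lambda_2=b$. On $J=[s_0,s_1]$ we have $\lambda_2\ge-b$, and therefore
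\begin{equation}\label{gap}
\lambda_1(s)<0<\lambda_3(s)\qquad\text{for } s\in J .
\end{equation}
Let $\varphi_s$ be an eigenfunction for $\lambda_2(s)$ with $\langle\varphi_s,\varphi_s\rangle_s=1$. It is unique up to sign, and the Schauder estimates bound it in $C^{3,\alpha}$ uniformly in $s$. So the signs can be chosen to make $s\mapsto\varphi_s$ continuous from $J$ to $C^{2,\alpha}(\sn)$.

Let $X$ and $Y$ be the spaces of invariant functions in $C^{2,\alpha}(\sn)$ and $C^\alpha(\sn)$. For $s\in J$, for $z$ in a large fixed ball of $X$, and for small real $\tau$, put
\[
G(s,\tau,z)=\frac1{c_{0,s}}\int_0^1DF(h_s+\xi\tau z)z\,d\xi\ \in Y .
\]
The map $G$ and its derivative in $z$ are continuous in all variables. Moreover,
\begin{equation}\label{G}
G(s,0,z)=\cL_sz,\qquad \tau\,c_{0,s}\,G(s,\tau,z)=F(h_s+\tau z)-F(h_s).
\end{equation}
Consider the following system for $(z,\beta)\in X\times\rr$:
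\begin{equation}\label{system}
G(s,\tau,z)+\beta\varphi_s=0,\qquad\langle z,\varphi_s\rangle_s=1 .
\end{equation}
For $\tau=0$ it has the solution $(z,\beta)=(\varphi_s,\lambda_2(s))$. Its linearization there is
\[
(\dot z,\dot\beta)\longmapsto\big(\cL_s\dot z+\dot\beta\varphi_s,\ \langle\dot z,\varphi_s\rangle_s\big).
\]
By \eqref{gap} and the Schauder theory, $\cL_s$ maps the orthogonal complement of $\varphi_s$ in $X$ isomorphically onto the orthogonal complement of $\varphi_s$ in $Y$. The linearization sends $(\zeta\varphi_s,\dot\beta)$ to $((\dot\beta-\lambda_2(s)\zeta)\varphi_s,\zeta)$. So it is an isomorphism from $X\times\rr$ onto $Y\times\rr$ for every $s\in J$, whether or not $\lambda_2(s)$ vanishes.

Since $J$ is compact, the implicit function theorem gives solutions $(z(s,\tau),\beta(s,\tau))$ of \eqref{system} for all $s\in J$ and all small $\tau$. They are continuous in $(s,\tau)$ and equal $(\varphi_s,\lambda_2(s))$ at $\tau=0$. For small $\tau>0$ we thus have
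\[
\beta(s_0,\tau)>0>\beta(s_1,\tau),
\]
and so $\beta(s,\tau)=0$ for some $s\in J$. Let $v=\tau z(s,\tau)$. By \eqref{G} and \eqref{system}, we have $F(h_s+v)=F(h_s)$ and $v\ne0$. Finally, $\|v\|_{C^{2,\alpha}}<\eta$ if $\tau$ is small enough.
\end{proof}

\section{A body with two negative eigenvalues}

It remains to find an $h\in\cH$ with $\lambda_2(h)<0$. We do this by finding two test functions with disjoint supports on which $Q_h$ is negative.

\subsection{Parallel bodies of thin ellipsoids}
The set
\[
\Gamma_0=[0,1]\times[1/2,1]^a\times[0,1]
\]
is a compact subset of $\Gamma$. Let $C>0$ be an upper bound on $\Gamma_0$ for all first partial derivatives of $\log\Phi$. Then
\begin{equation}\label{cbound}
c_l\le C\kappa_l^2\qquad\text{whenever }\kappa\in\Gamma_0 .
\end{equation}
Fix
\[
d=25(1+C).
\]
For $0<\varepsilon\le1/d$, let $E_\varepsilon$ be the invariant ellipsoid with support function
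\[
g=\sqrt{\varepsilon^2\cos^2\theta+\sin^2\theta}=\sqrt{\varepsilon^2+(1-\varepsilon^2)t}\, .
\]
Let $h^\varepsilon=1+d\,g$ be the support function of $B+dE_\varepsilon$. By \eqref{tform}, its radii are
\begin{equation}\label{radii}
r_0=1+\frac{d\varepsilon^2}{g^3},\qquad r_1=1+\frac{d\varepsilon^2}{g},\qquad r_2=1+\frac dg .
\end{equation}
So $h^\varepsilon\in\cH$. Since $g\ge\varepsilon$, we have $1\le r_1\le2$, and hence $\kappa\in\Gamma_0$ everywhere.

\subsection{A test function on the flat side}

\begin{lemm}\label{side}
Suppose $0<\varepsilon\le1/d$. The function $\varphi=(\sin^2\varepsilon-\sin^2\theta)_+$ satisfies $Q_{h^\varepsilon}(\varphi)<0$.
\end{lemm}

\begin{proof}
Let $0\le\theta<\varepsilon$. Then $g\le\sqrt2\,\varepsilon$, and \eqref{radii} gives $\kappa_0,\kappa_2\le3\varepsilon/d$. By \eqref{cbound} and \eqref{euler},
\[
c_0,\,c_2\le\frac{9C\varepsilon^2}{d^2},\qquad
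a\,r_1c_1\ge1-C(\kappa_0+\kappa_2)\ge1-\frac{6C\varepsilon}{d}\ge\frac12 .
\]
Since $r_1\le2$, it follows that $ac_1\ge1/4$.

Put $t_0=\sin^2\varepsilon$, so that $t_0\ge\varepsilon^2/4$ and $\varphi=t_0-t$. By \eqref{tform},
\[
R_0\varphi=t_0+3t-2\ge-2,\qquad R_1\varphi=t_0+t\ge t_0,\qquad R_2\varphi=t_0+t-2\ge-2 .
\]
Now \eqref{DF} gives
\[
c_0\,\cL_{h^\varepsilon}\varphi\ge\varepsilon^2\Big(\frac1{16}-\frac{36C}{d^2}\Big)>0,
\]
because $d^2>576C$. We have $w(0)=0$ and $\varphi(\varepsilon)=0$. So \eqref{SL} and integration by parts yield
\[
Q_{h^\varepsilon}(\varphi)=-\int_0^\varepsilon\varphi\,(\cL_{h^\varepsilon}\varphi)\,w\,d\theta<0 .\qedhere
\]
\end{proof}

\subsection{A test function on the rim}

\begin{lemm}\label{rim}
There is a $\delta\in(0,\pi/2)$ such that $\psi_\delta=(\sin\theta-\sin\delta)_+$ satisfies $Q_{h^\varepsilon}(\psi_\delta)<0$ for all sufficiently small $\varepsilon>0$.
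\end{lemm}

\begin{proof}
Consider first the limit $h^0=1+d\sin\theta$ on $0<\theta\le\pi/2$. Its radii are
\[
r_0=r_1=1,\qquad r_2=1+\frac d{\sin\theta}.
\]
Define $c_l$, $V$, $q$ and $w$ on this interval by the same formulas as before, and let $Q_0$ be the resulting quadratic form. Here $\kappa\in\Gamma_0$, $c_0=c_1$, and $\kappa_2\le(\sin\theta)/d$. By \eqref{euler} and \eqref{cbound},
\[
(a+1)c_0=1-r_2c_2\ge1-C/d\ge1/2 .
\]
So the function $\gamma=c_2/c_0$ satisfies
\[
0<\gamma\le\frac{2(a+1)C}{d^2}\,\sin^2\theta .
\]
From \eqref{V} and \eqref{qw},
\[
q=a+1+\gamma,\qquad w=\cos^a\theta\,\exp\Big(-\int_\theta^{\pi/2}\gamma\cot\vartheta\,d\vartheta\Big).
\]
Both functions are bounded and positive on $(0,\pi/2)$.

The function $\psi_0=\sin\theta$ has $R_0\psi_0=R_1\psi_0=0$ and $R_2\psi_0=1/\sin\theta$. The pointwise computation in Lemma \ref{lin} therefore gives
\[
\frac{(w\psi_0')'}{w}+q\psi_0=\frac{\gamma}{\sin\theta}.
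\]
The product $w\psi_0\psi_0'$ tends to $0$ at both endpoints. Hence
\[
Q_0(\psi_0)=-\int_0^{\pi/2}\gamma\,w\,d\theta<0 .
\]
By dominated convergence, $Q_0(\psi_\delta)\to Q_0(\psi_0)$ as $\delta\to0$. Fix $\delta>0$ with $Q_0(\psi_\delta)<0$.

As $\varepsilon\to0$, the functions $h^\varepsilon$ converge to $h^0$ uniformly, together with all derivatives in $t$, on the interval $\sin^2\delta\le t\le1$. So do the corresponding coefficients $c_l$. By \eqref{poles}, \eqref{Vt} and the normalization $V(\pi/2)=0$, the functions $V$, $q$ and $w$ converge uniformly on this interval. The interval contains the support of $\psi_\delta$, so $Q_{h^\varepsilon}(\psi_\delta)\to Q_0(\psi_\delta)<0$.
\end{proof}

The test function $\psi_0$ is the variation that enlarges the disc. In $\rr^3$ the disc would have to be replaced by a segment. Lengthening a segment only translates the two ends of its parallel body, so the term $\gamma$ would be absent and the argument would give no strict inequality. This agrees with Aleksandrov's theorem.

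\subsection{Non-uniqueness for the Aleksandrov--Chern problem}
The main result stated in the Introduction is the case $\Phi=\sigma_k$ of the next theorem.

\begin{theo}\label{main}
Suppose $n\ge4$ and $\Phi$ is a curvature function in the sense of Definition \ref{curvfn}. There exist origin-symmetric convex bodies $K,L\subset\rn$, with $C^\infty$ boundaries of positive curvature, that are not congruent and satisfy
\[
\Phi(\kappa_K(u))=\Phi(\kappa_L(u))\qquad\text{for all } u\in\sn .
\]
The body $K$ is the sum of a ball and an ellipsoid. If $\Phi=\sigma_k/\sigma_l$ with $0\le l<k\le n-3$, then both boundaries are real analytic.
\end{theo}

\begin{proof}
Take $\delta$ from Lemma \ref{rim}, and choose $\varepsilon<\delta$ so small that Lemmas \ref{side} and \ref{rim} both apply. The invariant Lipschitz functions $\varphi$ and $\psi_\delta$ have disjoint supports, so $Q_{h^\varepsilon}$ is negative definite on their two-dimensional span. By the min-max principle, $\lambda_2(h^\varepsilon)<0$.

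Apply Lemma \ref{bif} to $h=h^\varepsilon$ with a small $\eta$. The function $h_s$ is the support function of
\[
K=B+sdE_\varepsilon .
\]
Both $h_s$ and its principal radii are at least $1$. So, if $\eta$ is small, $h_s+v$ is the support function of an invariant body $L\in\kno$ with positive curvature. Both bodies are origin-symmetric, $K\ne L$, and $\Phi(\kappa_K)=\Phi(\kappa_L)$.

The function $h_L\in C^{2,\alpha}(\sn)$ solves the elliptic equation $F(h_L)=F(h_K)$, whose right side is smooth. Hence $h_L$ is smooth, see \cite[Lemma 17.16]{GT}. For $\Phi=\sigma_k/\sigma_l$, the equation and its right side are real analytic, and then so is $h_L$, see \cite{Mo}.

Suppose $K$ and $L$ were congruent. Both are origin-symmetric, so $L=B+sd\,TE_\varepsilon$ for some $T\in O(n)$. Then $TE_\varepsilon$ is an invariant ellipsoid that has the same semi-axes as $E_\varepsilon$ and differs from $E_\varepsilon$. This is possible only if $n=4$ and the two lengths are interchanged. In that case $v=sd(1-\varepsilon)$ at $\theta=0$, which is excluded by taking $\eta<s_0d(1-\varepsilon)$.
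\end{proof}

\begin{coro}
Suppose $2\le i<j\le n-1$. There exist origin-symmetric convex bodies $K,L\subset\rn$, with real analytic boundaries of positive curvature, that are not congruent and satisfy
\[
\frac{dS_i(K,\cdot)}{dS_j(K,\cdot)}=\frac{dS_i(L,\cdot)}{dS_j(L,\cdot)} .
\]
\end{coro}

\begin{proof}
The density of $S_i(K,\cdot)$ is a constant multiple of $\sigma_{n-1-i}(\kappa_K)/\sigma_{n-1}(\kappa_K)$. Apply Theorem \ref{main} with $k=n-1-i$ and $l=n-1-j$.
\end{proof}

For $n\ge4$, uniqueness in the Aleksandrov--Chern problem therefore fails for $1\le k\le n-3$, while it holds for $k=n-1$ by Minkowski's theorem. The function $\sigma_{n-2}$ vanishes on the cylinder $S^{n-3}\times\rr^2$, so the estimate \eqref{cbound} is not available for it. We do not know whether $\sigma_{n-2}$ determines the body.

\begin{thebibliography}{99}

\bibitem{Al42} A. D. Aleksandrov, \emph{Existence and uniqueness of a convex surface with a given integral curvature}, C. R. (Doklady) Acad. Sci. URSS \textbf{35} (1942), 131--134.

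\bibitem{Al56} A. D. Aleksandrov, \emph{Uniqueness theorems for surfaces in the large. I}, Vestnik Leningrad. Univ. \textbf{11} (1956), 5--17; Amer. Math. Soc. Transl. (2) \textbf{21} (1962), 341--354.

\bibitem{BLYZZ} K. J. B\"or\"oczky, E. Lutwak, D. Yang, G. Zhang and Y. Zhao, \emph{The dual Minkowski problem for symmetric convex bodies}, Adv. Math. \textbf{356} (2019), 106805.

\bibitem{Ch} S. S. Chern, \emph{Integral formulas for hypersurfaces in Euclidean space and their applications to uniqueness theorems}, J. Math. Mech. \textbf{8} (1959), 947--955.

\bibitem{F59} H. Federer, \emph{Curvature measures}, Trans. Amer. Math. Soc. \textbf{93} (1959), 418--491.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Gl} G. Glaeser, \emph{Fonctions compos\'ees diff\'erentiables}, Ann. of Math. \textbf{77} (1963), 193--209.

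\bibitem{GG} B. Guan and P. Guan, \emph{Convex hypersurfaces of prescribed curvatures}, Ann. of Math. \textbf{156} (2002), 655--673.

\bibitem{GLL} P. Guan, J. Li and Y. Y. Li, \emph{Hypersurfaces of prescribed curvature measure}, Duke Math. J. \textbf{161} (2012), 1927--1942.

\bibitem{GLM} P. Guan, C. Lin and X.-N. Ma, \emph{The existence of convex body with prescribed curvature measures}, Int. Math. Res. Not. (2009), 1947--1975.

\bibitem{GWZ} P. Guan, Z. Wang and X. Zhang, \emph{A proof of Alexandrov's uniqueness theorem for convex surfaces in $\rr^3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 329--336.

\bibitem{HNY} Q. Han, N. Nadirashvili and Y. Yuan, \emph{Linearity of homogeneous order-one solutions to elliptic equations in dimension three}, Comm. Pure Appl. Math. \textbf{56} (2003), 425--432.

\bibitem{HLYZ} Y. Huang, E. Lutwak, D. Yang and G. Zhang, \emph{Geometric measures in the dual Brunn--Minkowski theory and their associated Minkowski problems}, Acta Math. \textbf{216} (2016), 325--388; arXiv:2502.05436.

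\bibitem{Kr} M. A. Krasnosel'skii, \emph{Topological Methods in the Theory of Nonlinear Integral Equations}, Pergamon Press, 1964.

\bibitem{LLS} Y. Liu, X. Lu and Q. Sun, \emph{A unified approach to logarithmic Brunn--Minkowski inequalities and logarithmic Minkowski problems for geometric functionals}, arXiv:2611.33043.

\bibitem{Mo} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I}, Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem{S14} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge Univ. Press, 2014.

\bibitem{STW} W. Sheng, N. S. Trudinger and X.-J. Wang, \emph{Convex hypersurfaces of prescribed Weingarten curvatures}, Comm. Anal. Geom. \textbf{12} (2004), 213--232.

\bibitem{XY} G. Xiong and K. Yang, \emph{The uniqueness and non-uniqueness of solutions to the even dual Minkowski problem}, arXiv:2608.01912.

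\bibitem{Zh} Y. Zhao, \emph{The dual Minkowski problem for negative indices}, Calc. Var. Partial Differential Equations \textbf{56} (2017), Art. 18.

\end{thebibliography}

\end{document}
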